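\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\let\mc\mathcal
\let\der\partial
\let\ox\otimes
\let\phi\varphi
\let\leq\leqslant
\let\geq\geqslant
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Jumps of Newton polygons]{Jumps of Newton polygons\\ under reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Newton polygon, Hasse invariant, monodromy, abelian covers, reduction to characteristic $p$}
\subjclass[2020]{14F30 (14D07, 11G20, 14H30)}

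\begin{abstract}
We consider a smooth projective family in characteristic zero and its reductions modulo primes $p$. We prove that if a cohomology group of the fibers has infinite monodromy, then its Newton polygon is nonconstant for almost all reductions. Over a curve, the polygon jumps at no fewer than $cp$ points, where $c>0$ does not depend on $p$. The base need not be complete, the generic fiber need not be ordinary, and there is no other condition on the monodromy group.

For abelian covers of the projective line with group of exponent $m$, we show that every prime $p>m$ works. Hence every such family with a positive-dimensional Shimura variety contains a smooth curve which is not $\mu$-ordinary. The same calculation answers Kurihara's question on the Hasse--Witt determinants which are powers of the discriminant.
\end{abstract}

\maketitle

{\small\tableofcontents\par}

\section{Introduction}

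The Legendre family of elliptic curves has $(p-1)/2$ supersingular fibers modulo an odd prime $p$. Igusa \cite{I} obtained this number by showing, with the help of the hypergeometric equation, that the Hasse invariant has simple zeros. The general problem is to decide whether every family in characteristic zero with varying Hodge structure has, modulo large primes, smooth fibers at which the Newton polygon jumps.

For complete families of ordinary abelian varieties there is Raynaud's argument with the degree of the Hodge bundle, see \cite[Chapter XI]{MB2}. In general this argument meets two obstacles. The Hasse invariant may vanish identically, and its zeros may all lie at the boundary. Also, in characteristic $p$ there are non-isotrivial families with constant Newton polygon \cite{MB1}.

The problem has been studied in detail for covers of the projective line. For results on their generic invariants see \cite{B, LMS1}. Lin, Mantovan and Singal \cite{LMS2} considered the existence of smooth non-$\mu$-ordinary curves in families of cyclic covers, and obtained results for large $p$ under auxiliary conditions on the family. A mass formula for the non-ordinary curves in one-parameter families is given in \cite{CP}.

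\smallskip
In this paper we solve the general problem. We prove that {\it the Newton polygon is nonconstant for almost all reductions whenever the monodromy is infinite}, and that over a curve the number of jumps is at least $cp$. By the Legendre example, the order of growth cannot be improved. For a family over a number field, the monodromy is therefore finite as soon as the Newton polygon is constant for infinitely many primes. This may be compared with Katz's theorem \cite{K2}, in which finiteness of the monodromy is deduced from vanishing of the $p$-curvature.

In the general theorem we do not compute the constant $c$ or the excluded primes. For abelian covers of the line with group of exponent $m$, a second argument gives a jump for all $p>m$ and any number of branch points.

\smallskip
In Section \ref{sec NP} we fix notation and define the Hasse invariants which we use. They are obtained by dividing Frobenius on an exterior power by a power of $p$, as in the work of Goldring and Nicole \cite{GN} on unitary Shimura varieties.

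In Section \ref{sec zeros} we show that a solution modulo $p$ of an irreducible equation has at least $cp$ distinct zeros. The bound for multiplicities is Igusa's argument, written with a Wronskian. The main result, Theorem \ref{thm main}, is proved in Section \ref{sec main}.

In Section \ref{sec det} we consider determinants of coefficients of $\prod_i(t-z_i)^{M_i}$. When the matrix has the largest possible size, such determinants are products of powers of the differences $z_i-z_j$, see \cite[Section 7]{V} and \cite{Ku}. We prove a converse, Theorem \ref{thm HW}. As a consequence, Theorem \ref{thm Ku} answers a question of Kurihara \cite{Ku}, who had verified the answer for $p<200000$.

Abelian covers are treated in Section \ref{sec ab}, see Theorem \ref{thm ab}.

\section{Newton polygons}
\label{sec NP}

\subsection{Description of families}

Let $R\subset\C$ be a finitely generated ring and $U$ a smooth $R$-scheme of finite type with geometrically connected fibers. Let $X\to U$ be a smooth projective morphism with geometrically connected fibers. We fix an integer $w\geq0$. The {\it monodromy} is the action of $\pi_1(U(\C))$ on the $w$-th rational cohomology of a fiber.

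A {\it reduction} is a homomorphism $R\to k$, where $k=\overline\F_p$ for some prime $p$. A statement holds for {\it almost all reductions} if it holds for all those which do not annihilate some fixed nonzero element of $R$. If $R$ lies in a number field, this means all but finitely many $p$. By Chevalley's theorem on constructible images, in proving such a statement we may replace $R$ by a larger finitely generated subring of $\C$.

Let $W$ be the ring of Witt vectors of $k$, with Frobenius $\sigma$, and $K=W[1/p]$. The {\it Newton polygon} at $x\in U(k)$ is the Newton polygon of $H^w_{\rm cris}(X_x/W)\ox K$.

\subsection{$F$-crystals}

We recall some facts from \cite{K3}. Let $U_W$ be a smooth affine $W$-scheme with connected special fiber, and $\mc A$ the $p$-adic completion of its ring of functions. Extend $\sigma$ to a lift of Frobenius on $\mc A$. Each $x\in U(k)$ has a unique lift $\mc A\to W$ commuting with $\sigma$, the {\it Teichm\"uller point}. Since $\mc A/p\mc A$ is reduced, an element of $\mc A$ is divisible by $p^a$ if its values at all Teichm\"uller points are.

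A $\sigma$-linear map $F$ between projective $\mc A$-modules with connection is {\it horizontal} if $\nabla F=(F\ox\sigma^*)\nabla$. It is an {\it isogeny} if its linearization is invertible over $\mc A[1/p]$. An {\it $F$-crystal} is a finite projective $\mc A$-module $M$ with an integrable topologically quasi-nilpotent connection and a horizontal isogeny $F:M\to M$. We write $M_x$, $F_x$ for the fibers at the Teichm\"uller point. A bar denotes reduction modulo $p$.

By Grothendieck's theorem \cite[Theorem 2.3.1]{K3}, the Newton polygon of $M_x$ is constant on a dense open set. At every point it lies on or above this generic polygon and has the same endpoints. We call $x$ a {\it jump point} of $M$ if the two polygons differ.

\begin{lem}
\label{lem sum}
If an $F$-crystal $E$ is a direct summand of $\Lambda^bM$, then every jump point of $E$ is a jump point of $M$.
\end{lem}

\begin{proof}
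By strict convexity, the sum of the squares of the slopes at $x$ is at most its generic value, with equality if and only if $x$ is not a jump point. This sum is additive in direct sums. Hence a jump point of $E$ is a jump point of $\Lambda^bM$. The polygon of $\Lambda^bM_x$ is determined by that of $M_x$.
\end{proof}

\subsection{Hodge filtration}

Let $F:M\to M'$ be an injective $\sigma$-linear map between free $W$-modules of the same finite rank. Denote by $\Fil^i\bar M$ the image of $F^{-1}(p^iM')$ in $\bar M$.

\begin{lem}
\label{lem fil}
This filtration is compatible with direct sums and exterior powers. If $a$ is the largest integer with $\Fil^a\bar M=\bar M$, then $p^{-a}F$ maps $M$ to $M'$, and the kernel of its reduction is $\Fil^{a+1}\bar M$.
\end{lem}

\begin{proof}
Choose bases $(e_l)$, $(e'_l)$ with $Fe_l=p^{a_l}e_l'$. Then $\Fil^i\bar M$ is spanned by the $\bar e_l$ with $a_l\geq i$, and all the statements follow.
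\end{proof}

After localizing $R$ we may assume that $R$ is smooth over $\Z$, that the Hodge cohomology sheaves of $X/U$ are locally free, and that the Hodge spectral sequence degenerates. Every reduction then lifts to a homomorphism $R\to W$. For affine $U$, the bundle $H=H^w_{\rm dR}(X/U)$ with the Gauss--Manin connection becomes an $F$-crystal over $\mc A$ with fibers $H^w_{\rm cris}(X_x/W)$, see \cite[Section 7]{BO}. By Mazur's theorem \cite{Ma}, \cite[Theorem 8.26]{BO}, {\it the filtration of $\bar H_x$ defined by $F_x$ is the Hodge filtration}.

\subsection{Hasse invariants}
\label{sec Ha}

Let $\Psi$ be an injective $\sigma^h$-linear endomorphism of a free $W$-module of finite rank. Denote by $\ord\Psi$ the exponent of the largest power of $p$ dividing $\Psi$. The {\it least slope} of $\Psi$ is
\[
\lambda(\Psi)=\lim_{N\to\infty}\frac1N\ord\Psi^N .
\]
It is additive in tensor products. It is positive if $\bar\Psi$ is nilpotent, and zero otherwise.

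Let $V_j$, $j\in\Z/h\Z$, be finite projective $\mc A$-modules with connection, and $\Psi_j:V_j\to V_{j+1}$ horizontal $\sigma$-linear isogenies. Put $\Psi=\Psi_{h-1}\cdots\Psi_0$. Assume that there is a surjective linear form $\pi:\bar V_0\to\bar{\mc A}$ such that
\begin{equation}
\label{ker}
\ker\bar\Psi_{0,x}=\ker\pi(x)\qquad\text{for all }x\in U(k).
\end{equation}
Choose $s_0\in\bar V_0$ with $\pi(s_0)=1$, and set $s_{j+1}=\bar\Psi_j(s_j)$ for $j=0,\dots,h-1$. We call the function $\pi(s_h)$ the {\it Hasse invariant}.

\begin{lem}
\label{lem Ha}
The sections $s_1,\dots,s_h$ are horizontal. We have $\lambda(\Psi_x)>0$ if and only if $\pi(s_h)$ vanishes at $x$.
\end{lem}

\begin{proof}
The map $\sigma^*$ on $1$-forms is divisible by $p$. Hence $\bar\Psi_j$ sends every section to a horizontal one. The map $\bar\Psi_x$ annihilates the hyperplane $\ker\pi(x)$ and sends $s_0(x)$ to $s_h(x)$. So it is nilpotent exactly when $s_h(x)$ lies in that hyperplane.
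\end{proof}

\section{Zeros of solutions modulo $p$}
\label{sec zeros}

In this section $U$ is an affine curve over $R$.

\begin{thm}
\label{thm zeros}
Let $V$ be a vector bundle of rank $r$ with connection on $U$. Assume that $V_\C$ is irreducible and has regular singularities with unipotent local monodromy. Let $\pi:V\to\mc O_U$ be a nonzero linear form. Then there is $c>0$ such that for almost all reductions and every nonzero horizontal section $s$ of $V_k$ the following hold.
\begin{enumerate}
\item[(i)] The function $\pi(s)$ is nonzero.
\item[(ii)] If $r\geq2$, then $\pi(s)$ has at least $cp$ distinct zeros in $U(k)$.
\end{enumerate}
\end{thm}

We enlarge $R$ so that $U=C\setminus D$, where $C$ is a smooth projective curve and $D$ is \'etale over $R$. We may assume that $V$ extends to a bundle $\mc V$ on $C$ with a logarithmic connection whose residues are nilpotent \cite{D1}. The form $\pi$ extends to a map $\mc V\to L=\mc O(aD)$ for some $a\geq0$.

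Let $\ell\subset\mc V_k$ be the line subbundle generically spanned by $s$. It is preserved by the connection. The residues on $\ell$ are nilpotent, hence zero, so the connection on $\ell$ has no poles.

\subsection{Degree}

\begin{lem}
\label{lem deg}
If $r\geq2$, then for almost all reductions every horizontal line subbundle $\ell\subset\mc V_k$ has degree at most $-p$.
\end{lem}

\begin{proof}
The degrees of the line subsheaves of the fibers of $\mc V$ over $\operatorname{Spec}R$ are bounded above. So the line subsheaves of nonnegative degree are parametrized by a finite union of Quot schemes, projective over $R$. The horizontal ones form a closed subscheme. It has no complex points over the inclusion $R\subset\C$, since $V_\C$ is irreducible of rank at least two. Its image in $\operatorname{Spec}R$ is therefore a proper closed subset. Outside this subset $\deg\ell<0$.

By the residue theorem, the degree of a line bundle with a connection without poles is zero in $k$. Hence $p$ divides $\deg\ell$.
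\end{proof}

\subsection{Multiplicities}

\begin{lem}
\label{lem mult}
There is $N$ such that for almost all reductions and every horizontal line subbundle $\ell\subset\mc V_k$, the map $\pi:\ell\to L_k$ is nonzero and its zeros have multiplicity at most $N$.
\end{lem}

\begin{proof}
Trivialize $L$ locally, so that $\pi$ becomes a section of $\mc V^*$. Let $\der$ be a local generator of the logarithmic tangent bundle. The Wronskians
\[
\pi\wedge\nabla_\der\pi\wedge\dots\wedge\nabla_\der^{r-1}\pi
\]
glue to a section $\mc W$ of $\det\mc V^*\ox L^{r}\ox\Omega^1_C(\log D)^{r(r-1)/2}$. Over $\C(C)$ the derivatives of $\pi$ span a nonzero horizontal subspace, which is the whole space by irreducibility. Hence $\mc W\ne0$, and $\mc W_k\ne0$ for almost all reductions. The orders of the zeros of $\mc W_k$ are bounded by the degree $N_0$ of this line bundle.

Let $v$ be a generator of $\ell$ near $x\in C(k)$. Write $\nabla_\der v=\alpha v$ with $\alpha$ regular, and $y=\pi(v)$. Then
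\[
(\nabla_\der^i\pi)(v)=(\der-\alpha)^iy .
\]
Since $v$ is part of a local basis of $\mc V_k$, these functions form a column of the matrix with determinant $\mc W_k$. Hence $y\neq0$ and $\ord_xy-(r-1)\leq\ord_x\mc W_k\leq N_0$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{thm zeros}.}
Part (i) follows from Lemma \ref{lem mult}. If $r\geq2$, then $\pi:\ell\to L_k$ has at least $p$ zeros counted with multiplicity, by Lemma \ref{lem deg}. So it has at least $p/N-\deg D$ distinct zeros in $U(k)$, and each of them is a zero of $\pi(s)$. After excluding finitely many $p$ we may take $c=1/(2N)$.
\qed

\section{Jumps of the Newton polygon}
\label{sec main}

\subsection{Main theorem}

\begin{thm}
\label{thm main}
Assume that the monodromy of $X\to U$ in degree $w$ is infinite. Then for almost all reductions the Newton polygon is not constant on $U(k)$.

If $U$ is a curve over $R$, then there is $c>0$ such that for almost all reductions the Newton polygon differs from the generic one at no fewer than $cp$ points of $U(k)$.
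\end{thm}

The proof occupies Sections \ref{sec pre}--\ref{sec end}.

\subsection{Preliminary reductions}
\label{sec pre}

By the Lefschetz theorem there is a smooth affine curve mapping to $U_\C$ surjectively on fundamental groups. So it is enough to prove the second statement. For this we may enlarge $R$, shrink $U$, and replace $U$ by a connected finite \'etale cover. The Gauss--Manin connection has regular singularities and quasi-unipotent local monodromy \cite{K1}. Passing to the cover which trivializes the monodromy modulo $3$, we assume that $U$ is affine and the local monodromy is unipotent.

If the Hodge filtration of $H_\C$ were horizontal, the monodromy would preserve a lattice and the positive definite Hodge form, and would be finite. Choose $i$ such that $\Fil^iH$ is not horizontal. Put
\[
b=\rk(H/\Fil^iH),\qquad T=\Lambda^bH,
\]
and give $T$ the induced filtration. Let $a$ be the largest integer with $\Fil^aT=T$. Then $\gr^aT=\Lambda^b(H/\Fil^iH)$. A subbundle is horizontal if and only if its Pl\"ucker line is. Hence
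\begin{equation}
\label{nonhor}
\rk\gr^aT=1,\qquad \Fil^{a+1}T\ \text{is not horizontal},
\end{equation}
and the same holds for almost all reductions.

By Deligne's semisimplicity theorem \cite[Theorem 4.2.6]{D2} we may assume that
\begin{equation}
\label{iso}
T=\bigoplus_{j\in J}T_j,\qquad T_j=V_j\ox_R R^{m_j},
\end{equation}
where the connections $V_{j,\C}$ are irreducible and pairwise non-isomorphic. The algebra $A=\prod_j\operatorname{Mat}_{m_j}(R)$ acts on $T$, and $A_\C$ is the algebra of all horizontal endomorphisms of $T_\C$.

Let $a_j$ be the largest integer with $T_j\subset\Fil^{a_j}T$, and let
\[
q_j:T_j\to\gr^{a_j}T
\]
be the projection. We shrink $U$ so that the bundles $\gr^lT$ are free and each $q_j$ is nonzero at every point. Let $\epsilon_1,\dots,\epsilon_{m_j}$ be the standard basis of $R^{m_j}$. The coordinates of the maps
\begin{equation}
\label{forms}
q_{j,l}:V_j\to\gr^{a_j}T,\qquad v\mapsto q_j(v\ox\epsilon_l),
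\end{equation}
are finitely many linear forms. We consider only reductions for which Theorem \ref{thm zeros} applies to all the nonzero ones, with a common constant $c$.

\subsection{Frobenius and the isotypic components}

We keep the notation $T$, $T_j$, $V_j$ for the corresponding modules over $\mc A$.

\begin{lem}
\label{lem norm}
For almost all reductions there is a $\sigma$-linear automorphism $u\mapsto u'$ of the algebra $A_K$ such that $Fu=u'F$ on $T[1/p]$.
\end{lem}

\begin{proof}
Let $e$ be the relative dimension of $X/U$ and $Y$ the $2b$-th fiber power of $X$ over $U$. By Poincar\'e duality and the K\"unneth formula, $\End(H^{\ox b})$ is a direct summand of $H^{2eb}_{\rm dR}(Y/U)$. Applying the antisymmetrizer on both sides we get a horizontal projection
\[
H^{2eb}_{\rm dR}(Y/U)\to\End T .
\]
After enlarging $R$, the scheme $Y$ has a smooth projective compactification $Z$ over $R$ with free de Rham cohomology. Restriction to $Y$, followed by the projection, gives a map $\rho:H^{2eb}_{\rm dR}(Z/R)\to\End T$.

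By the global invariant cycle theorem \cite[Theorem 4.1.1]{D2}, every monodromy invariant class on a complex fiber of $Y\to U$ is the restriction of a class on $Z_\C$. So the image of $\rho_\C$ is $A_\C$. After localizing $R$, the image of $\rho$ is $A$.

The space $H^{2eb}_{\rm dR}(Z/R)\ox_RK=H^{2eb}_{\rm cris}(Z_k/W)\ox K$ has its own Frobenius $F_Z$. Restriction to a fiber and the K\"unneth projections commute with Frobenius, and Frobenius multiplies the Poincar\'e pairing of $X_x$ by $p^e$. Hence
\[
F\circ\rho(\xi)=p^{-eb}\rho(F_Z\xi)\circ F
\]
at every Teichm\"uller point, and therefore over $\mc A[1/p]$. This gives an element $u'\in A_K$ for each $u\in A_K$. It is unique since $F$ is an isogeny. The map $u\mapsto u'$ is an injective $\sigma$-linear ring homomorphism, hence an automorphism.
\end{proof}

The automorphism permutes the simple factors of $A_K$. So there is a permutation $j\mapsto j'$ of $J$ with $F(T_j)\subset T_{j'}$ and $m_j=m_{j'}$.

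\begin{lem}
\label{lem fact}
On $T_j$ we have
\begin{equation}
\label{fact}
F=p^{a_j}\,\Psi_j\ox G_j ,
\end{equation}
where $\Psi_j:V_j\to V_{j'}$ is a horizontal $\sigma$-linear isogeny and $G_j$ is an injective $\sigma$-linear endomorphism of $W^{m_j}$. For every $x\in U(k)$,
\begin{equation}
\label{ker2}
\ker(\bar\Psi_{j,x}\ox\bar G_j)=\ker q_j(x).
\end{equation}
\end{lem}

\begin{proof}
By the Skolem--Noether theorem, on the $j$-th factor we have $u'=g\sigma(u)g^{-1}$ with $g\in GL_{m_j}(K)$. Scale $g$ so that its entries lie in $W$ and one of them is a unit. Put $G_j=g\sigma$. The map $(1\ox g^{-1})F$ commutes with the matrix units. Hence $F=\Psi'_j\ox G_j$ for some $\Psi'_j$. Looking at the unit entry of $g$, we see that $\Psi_j'$ is integral and horizontal, and that $\ord\Psi'_{j,x}=\ord (F_x|T_{j,x})$ for all $x$.

By Mazur's theorem and Lemma \ref{lem fil}, the Hodge filtration of $\bar T_x$ is the direct sum of the filtrations defined by the maps $F_x:T_{j,x}\to T_{j',x}$. Since $q_j(x)\ne0$, the same lemma shows that $\ord (F_x|T_{j,x})=a_j$ and that the reduction of $p^{-a_j}F_x$ on $T_{j,x}$ has kernel $\ker q_j(x)$. So $\Psi_j=p^{-a_j}\Psi_j'$ is integral and has the stated properties.
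\end{proof}

\begin{lem}
\label{lem block}
Exactly one index $j$ has $a_j=a$. For this index $\rk V_j\geq2$, and $\bar\Psi_{j,x}$ has rank one for all $x$.
\end{lem}

\begin{proof}
We saw that $\gr^a\bar T_x=\bigoplus_j\gr^a\bar T_{j,x}$. This space has dimension one by \eqref{nonhor}, which gives the first statement. By \eqref{ker2} the map $\bar\Psi_{j,x}\ox\bar G_j$ has rank one, and so does each of its factors. If $\rk V_j=1$, then
\[
\Fil^{a+1}\bar T=(\bar V_j\ox\ker\bar G_j)\oplus\bigoplus_{l\ne j}\bar T_l
\]
is horizontal. This contradicts \eqref{nonhor}.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
\label{sec end}

Denote by $0$ the index of Lemma \ref{lem block}, and by $0,1,\dots,h-1$ its orbit under $j\mapsto j'$. For each $j$ in the orbit choose $l(j)$ with $\bar G_j\epsilon_{l(j)}\ne0$. By \eqref{ker2},
\[
\ker\bar\Psi_{j,x}=\ker q_{j,l(j)}(x),
\]
and this is a proper subspace of $\bar V_{j,x}$. In particular the linear form $\pi=q_{0,l(0)}$ is surjective on $\bar V_0$ and satisfies \eqref{ker}. Define $s_0,\dots,s_h$ as in Section \ref{sec Ha}.

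We have $s_1\ne0$. Suppose that $1\leq j<h$ and $s_j\neq0$. The section $s_j$ is horizontal, so $q_{j,l(j)}(s_j)\ne0$ by Theorem \ref{thm zeros}(i). Hence $s_{j+1}\ne0$. Thus $s_h$ is a nonzero horizontal section of $\bar V_0$. By Theorem \ref{thm zeros}, the Hasse invariant $\pi(s_h)$ is nonzero and has at least $cp$ distinct zeros.

The $F$-crystal $E=T_0\oplus\dots\oplus T_{h-1}$ is a direct summand of $T$. Its Frobenius permutes the summands cyclically, and \eqref{fact} gives
\[
h\,\lambda(F_x|E_x)=a_0+\dots+a_{h-1}+\lambda(G_{h-1}\cdots G_0)+\lambda(\Psi_x).
\]
Only the last term depends on $x$. By Lemma \ref{lem Ha} it is zero generically and positive at the zeros of $\pi(s_h)$. These zeros are jump points of $E$, and by Lemma \ref{lem sum} they are jump points of $H$.
\qed

\begin{rem}
The converse holds as well. If the monodromy is finite, we may make it trivial by a finite \'etale cover. By the global invariant cycle theorem, for almost all reductions each $H_x\ox K$ is then the quotient of the crystalline cohomology of a compactification of $X$ by a subspace independent of $x$. So the Newton polygon is constant.
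\end{rem}

\subsection{Corollary of Theorem \ref{thm main}}

Call a fiber {\it ordinary in degree $w$} if its Newton polygon equals its Hodge polygon. The generic Newton polygon lies on or above the Hodge polygon \cite{Ma}, so the fiber at a jump point is not ordinary. Applying Theorem \ref{thm main} to the open subsets of $U$ we obtain the following.

\begin{cor}
If the monodromy in degree $w$ is infinite, then the closed points of $U$ whose fibers are not ordinary in degree $w$ are Zariski dense. They occur in every sufficiently large characteristic.
\qed
\end{cor}

For example, this applies to every abelian variety over a finitely generated field of characteristic zero which cannot be defined over $\overline\Q$. It says nothing about a single variety over a number field, the setting of Elkies' theorem \cite{E}.

\section{Hasse--Witt determinants}
\label{sec det}

\subsection{Flat complements}
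\label{sec flat}

Let $d\geq0$, and let $\mu_1,\dots,\mu_n\in k\setminus\{0,1\}$ satisfy $\sum_i\mu_i=d+1$ in $k$. Write $z=(z_1,\dots,z_n)$ and $\der_i=\der/\der z_i$. Let $\mc P$ be the space of polynomials in $t$ of degree less than $d$ over the field $k(z)$. Put
\[
\mc E=\mc P\oplus\bigoplus_{j=1}^n\frac{k(z)}{t-z_j}\,.
\]
Define
\begin{equation}
\label{ops}
\delta Q=\frac{\der Q}{\der t}-Q\sum_{j=1}^n\frac{\mu_j}{t-z_j}\,,
\qquad
\nabla_i\phi=\der_i\phi+\frac{\mu_i}{t-z_i}\,\phi .
\end{equation}
These are the derivatives in $t$ and $z_i$, conjugated by $\prod_j(t-z_j)^{-\mu_j}$. If $Q$ is a polynomial in $t$ of degree at most $d+1$, then $\delta Q\in\mc E$. If $\phi\in\mc E$ has no pole at $z_i$, then $\nabla_i\phi\in\mc E$.

We call a subspace $\mc N\subset\mc E$ a {\it flat complement} if
\begin{enumerate}
\item[(a)] $\mc E=\mc P\oplus\mc N$;
\item[(b)] $\delta Q\in\mc N$ whenever $\deg Q\leq d+1$;
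\item[(c)] $\nabla_i\phi\in\mc N$ whenever $\phi\in\mc N$ has no pole at $z_i$.
\end{enumerate}
By (a), such a subspace has a unique basis of the form
\[
\phi_j(t)=\frac1{t-z_j}-b_j(t),\qquad b_j\in\mc P,\quad j=1,\dots,n.
\]
The coordinates of an element of $\mc N$ in this basis are its residues. For $P\in k[t]$ of degree less than $d$ we have
\begin{equation}
\label{Bj}
\nabla_jP\equiv\mu_j\Big(\frac{P(t)-P(z_j)}{t-z_j}+P(z_j)\,b_j(t)\Big)\pmod{\mc N}.
\end{equation}
The right-hand side defines a linear operator on $\mc P$ with trace
\[
\theta_j=\mu_j\,b_j(z_j).
\]

\begin{thm}
\label{thm flat}
Let $1\leq d\leq n-3$. There is no flat complement such that
\begin{equation}
\label{log}
\theta_j=\sum_{i\ne j}\frac{e_{ij}}{z_j-z_i}\,,\qquad j=1,\dots,n,
\end{equation}
with constants $e_{ij}\in k$.
\end{thm}

\subsection{Differential equations for a flat complement}

Let $\mc N$ be a flat complement. Put
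\[
K_j(t)=(t-z_j)\phi_j(t),\qquad K_{ij}=K_j(z_i).
\]
The polynomial $K_j$ has degree at most $d$, and $K_j(z_j)=1$, $K_j'(z_j)=-b_j(z_j)$.

\begin{lem}
For distinct indices $i,j,l$ we have
\begin{align}
\label{K1}
\der_lK_{ij}&=\mu_l\Big(\frac1{z_l-z_j}-\frac1{z_l-z_i}\Big)(K_{il}K_{lj}-K_{ij}),\\
\label{K2}
\der_l\theta_j&=\mu_l\mu_j\,\frac{K_{jl}K_{lj}-1}{(z_l-z_j)^2}\,.
\end{align}
\end{lem}

\begin{proof}
By (c), $\nabla_l\phi_j\in\mc N$. Comparing residues we get
\[
\nabla_l\phi_j=\mu_l\,\phi_j(z_l)\,\phi_l+\frac{\mu_l}{z_j-z_l}\,\phi_j .
\]
After multiplication by $t-z_j$ this becomes
\[
\der_lK_j(t)=\mu_l\,\frac{t-z_j}{(t-z_l)(z_l-z_j)}\,\big(K_l(t)K_{lj}-K_j(t)\big).
\]
Setting $t=z_i$ gives \eqref{K1}. Differentiating in $t$ at $t=z_j$ gives \eqref{K2}.
\end{proof}

\begin{lem}
\label{lem nz}
All the functions $K_{ij}$ are nonzero.
\end{lem}

\begin{proof}
By (b), $\delta Q=-\sum_l\mu_lQ(z_l)\phi_l$. Take $Q=(t-z_i)S$ with $\deg S\leq d$ and set $t=z_i$. We obtain
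\[
(1-\mu_i)S(z_i)=\sum_{l\ne i}\mu_l\,S(z_l)\,K_{il}\,.
\]
We can choose $S$ to vanish at any $d$ of the points $z_l$, $l\ne i$, but not at $z_i$. Since $\mu_i\ne1$, we have $K_{il}\ne0$ for at least $d+1$ indices $l\ne i$.

Suppose that $K_{ij}=0$. Then \eqref{K1} gives $K_{lj}=0$ for each of these indices $l$. So the nonzero polynomial $K_j$ has more than $d$ roots, which is impossible.
\end{proof}

\noindent
{\it Proof of Theorem \ref{thm flat}.}
Assume \eqref{log}. By \eqref{K2} and Lemma \ref{lem nz}, the products $K_{ij}K_{ji}$ are nonzero constants. Applying $\der_l$ to such a product and using \eqref{K1}, we find
\[
K_{il}K_{lj}K_{ji}=K_{jl}K_{li}K_{ij}\,.
\]
The product of the two sides is a constant, so each side is a constant. Hence
\[
X^l_{ij}=\frac{K_{il}K_{lj}}{K_{ij}}
\]
is a constant, and $X^l_{ij}=X^l_{ji}$. Equation \eqref{K1} now reads
\[
\frac{\der_lK_{ij}}{K_{ij}}=\mu_l\,(X^l_{ij}-1)\Big(\frac1{z_l-z_j}-\frac1{z_l-z_i}\Big).
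\]

Let $i,j,q,l$ be distinct. The logarithmic derivative in $z_l$ of the constant $K_{ij}K_{jq}K_{qi}$ is zero. Its residue at $z_l=z_j$ is $\mu_l(X^l_{ij}-X^l_{jq})$. Hence $X^l_{ij}=X^l_{qj}$, that is,
\[
\frac{K_l(z_i)}{K_j(z_i)}=\frac{K_l(z_q)}{K_j(z_q)}\,.
\]
So $K_l/K_j$ takes the same value at $n-2\geq d+1$ points. It follows that the polynomials $K_1,\dots,K_n$ are proportional to each other.

A root of $K_1$ in an algebraic closure of $k(z)$ would then be different from all the $z_j$, and would be a zero of every element of $\mc N$. But $\delta(1)$ and $\delta(t)$ lie in $\mc N$, and $\delta(t)-t\,\delta(1)=1$. Hence $K_j=1$ and $b_j=0$ for all $j$. Thus the elements of $\mc N$ have zero polynomial part. On the other hand $\delta(t^2)\in\mc N$, and its polynomial part has constant term $-\sum_j\mu_jz_j\ne0$. This is a contradiction.
\qed

\subsection{Zeros of the determinant}

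For a polynomial $\Phi(t)=\sum_ic_it^i$ put
\[
D_d(\Phi)=\det(c_{ip-l})_{i,l=1}^d .
\]

\begin{thm}
\label{thm HW}
Let $M_1,\dots,M_n$ be integers with $1\leq M_i\leq p-2$ and $\sum_iM_i=(d+1)(p-1)$, where $1\leq d\leq n-3$. Let $\Phi=\prod_i(t-z_i)^{M_i}$. Then $D_d(\Phi)$ vanishes at some point of $k^n$ with distinct coordinates.
\end{thm}

\begin{proof}
Otherwise $D=D_d(\Phi)$ is a nonzero constant times a product of powers of the $z_i-z_j$. Put $\mu_i=-M_i$. Define $I:\mc E\to k(z)^d$ by taking the coefficients of $t^{p-1},\dots,t^{dp-1}$ in the polynomial $\phi\,\Phi$, as in \cite{SV}. Then $I(\delta Q)=0$ and $I(\nabla_i\phi)=\der_iI(\phi)$. The restriction of $I$ to $\mc P$ has determinant $D\ne0$. So $\ker I$ is a flat complement.

As in \cite[Section 7]{V}, the determinant satisfies the trace of the differential equation. By \eqref{Bj} this means $\der_jD=\theta_jD$. Hence \eqref{log} holds, contrary to Theorem \ref{thm flat}.
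\end{proof}

\subsection{Powers of the discriminant}

Let $r\geq2$, $e\geq1$, $1\leq d\leq p$, and $f=\prod_{i=1}^r(t-x_i)$. Kurihara \cite[Theorem 1]{Ku} proved that the conditions in the next theorem are sufficient, and asked whether they are necessary for all $p$.

\begin{thm}
\label{thm Ku}
We have $D_d(f^e)=\varepsilon\prod_{i<j}(x_i-x_j)^g$ for some $\varepsilon\in\F_p^\times$ and some integer $g>0$ if and only if $(p-1)/2<e\leq p-1$ and one of the following holds:
\begin{enumerate}
\item[(i)] $d=r$ and $e=p-1$;
\item[(ii)] $d=r-1$ and $r(p-1-e)\leq p-1$;
\item[(iii)] $d=r-2$ and $r(p-1-e)=p-1$.
\end{enumerate}
\end{thm}

\begin{proof}
We prove necessity. Comparing total degrees and degrees in $x_1$, we get
\begin{equation}
\label{degs}
g\,\frac{r(r-1)}2=red-(p-1)\frac{d(d+1)}2\,,\qquad g(r-1)\leq de .
\end{equation}
Hence $re\leq(d+1)(p-1)$. The last row of the matrix is nonzero, so $re\geq d(p-1)$. Thus $M=(d+1)(p-1)-re$ lies in $[0,p-1]$.

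For $\deg P<d$ we have $\deg(Pf^e)\leq(d+1)p-2$. So $D_d(f^e)$ is the determinant of the operator on polynomials of degree less than $d$ which sends $P$ to $\sum_i\gamma_it^{i-1}$, where $\gamma_i$ is the coefficient of $t^{ip-1}$ in $Pf^e$. If $e\geq p$, all values of this operator are divisible by $\prod_i(t-x_i^p)$, and the determinant is zero. Hence $e\leq p-1$. If $e=p-1$, then $d\leq r\leq d+1$, which gives (i) or (ii). Let $e\leq p-2$. There are three cases.

If $M=0$, then $d\geq r-2$ by Theorem \ref{thm HW}. Also $(d+1)(p-1)=re<r(p-1)$. This gives (iii).

If $M=p-1$, then the last row is $(0,\dots,0,1)$. So $d\geq2$ and $D_d(f^e)=D_{d-1}(f^e)$. The previous case, applied to $d-1$, gives (ii).

Let $1\leq M\leq p-2$, and suppose that $d\leq r-2$. Apply Theorem \ref{thm HW} with $n=r+1$ and exponents $e,\dots,e,M$. We get distinct $z_1,\dots,z_n\in k$ and a nonzero $P\in k[t]$ of degree less than $d$ such that $P\Phi\,dt$ is exact. The substitution $t=z_n+1/s$ turns this form into
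\[
s^{-(d+1)p}\,\tilde P(s)\prod_{i=1}^r(s-x_i)^e\,ds,\qquad x_i=\frac1{z_i-z_n}\,,
\]
with $\tilde P\ne0$ of degree less than $d$. Multiplication by a $p$-th power preserves exactness. So $D_d(f^e)$ vanishes at these distinct $x_i$, a contradiction. Hence $d\geq r-1$. Together with $d(p-1)\leq re<r(p-1)$ this gives (ii).

It remains to see that $e>(p-1)/2$. In case (ii), formula \eqref{degs} gives $0<g=2e-(p-1)$. In case (iii) we have $r\geq3$ and $e=(r-1)(p-1)/r$. Case (i) is clear.
\end{proof}

\section{Abelian covers of the projective line}
\label{sec ab}

\subsection{Non-$\mu$-ordinary curves}

Let $G$ be a finite abelian group of exponent $m$. Fix nontrivial elements $g_1,\dots,g_r$ which generate $G$ and have product $1$. Consider the family of smooth $G$-covers of $\mathbb P^1$ with these local monodromies at distinct points $z_1,\dots,z_r\in\mathbb A^1$.

We call the family {\it indefinite} if for some character $\tau$ both $\tau$ and $\tau^{-1}$ occur in the space of holomorphic differentials. This says that the associated Shimura variety has positive dimension, see \cite{LMS1}. The {\it $\mu$-ordinary} polygon is the lowest Newton polygon on that Shimura variety.

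\begin{thm}
\label{thm ab}
For every indefinite family and every prime $p>m$, the Newton polygon of the smooth covers over $\overline\F_p$ is not constant. In particular, the family contains a smooth curve which is not $\mu$-ordinary.
\end{thm}

The cohomology of the quotient by $\ker\tau$ is a direct summand of the cohomology of the cover. By Lemma \ref{lem sum} we may pass to this quotient and forget the points over which it is unramified. So we assume that $\tau$ is faithful, and denote the number of branch points by $n$. The family is defined over the ring $\mc O=W[z,(z_i-z_j)^{-1}]$, which is a unique factorization domain.

\subsection{Cohomology of the covers}
\label{sec coh}

Let $\chi$ be a faithful character. The $\chi$-part of the function field of the cover is spanned over the function field of $\mathbb P^1$ by
\[
\Phi=\prod_{i=1}^n(t-z_i)^{-\mu_i},\qquad \mu_i\in\tfrac1m\Z,\quad 0<\mu_i<1,\quad \sum_i\mu_i=d+1\in\Z .
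\]
Since $p>m$, no $\mu_i$ is congruent to $0$ or $1$ modulo $p$. Let $H_\chi$ be the $\chi$-part of the first de Rham cohomology, and $\omega_\chi\subset H_\chi$ the holomorphic part.

Put $B=\sum_i[z_i]$. The $\chi$-part of the de Rham complex, as a complex on $\mathbb P^1$, is
\[
\Phi\cdot\mc O_{\mathbb P^1}\big((d+1)[\infty]-B\big)\longrightarrow\Phi\cdot\Omega^1_{\mathbb P^1}\big((d+1)[\infty]\big).
\]
Twisting both terms by $B$ does not change the cohomology, because the quotient complex is multiplication by the unit $-\mu_i$ at $z_i$. The twisted sheaves have no higher cohomology. Hence, with $\mc E$ and $\mc P$ now taken over $\mc O$, the map $\phi\mapsto[\phi\,\Phi\,dt]$ gives
\begin{equation}
\label{Hchi}
H_\chi=\mc E/\{\delta Q:\deg Q\leq d+1\},\qquad \omega_\chi=\mc P .
\end{equation}
These modules have ranks $n-2$ and $d$. If $\phi$ has no pole at $z_i$, then the Gauss--Manin derivative of its class along $z_i$ is the class of $\nabla_i\phi$. Indeed, this holds in characteristic zero by differentiation under the integral sign, and $H_\chi$ has no $p$-torsion.

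\begin{lem}
\label{lem det}
For every generator $\xi$ of $\det\bar H_\chi$ we have $\nabla_j\xi=\sum_{i\ne j}\frac{e_{ij}}{z_j-z_i}\,\xi$ with constants $e_{ij}\in k$.
\end{lem}

\begin{proof}
The module $\det H_\chi$ has a generator over $\mc O$. In characteristic zero its connection has regular singularities with constant exponents. So for this generator the formula holds with constants in $K$. They lie in $W$, since the connection is defined over $\mc O$. Reduce modulo $p$. Any other generator differs from this one by a constant times a product of powers of the $z_i-z_j$.
\end{proof}

\begin{lem}
\label{lem gen}
Let $S$ be a horizontal subspace of $\bar H_\chi\ox k(z)$, and $\omega=\bar\omega_\chi\ox k(z)$. Then $S\cap\omega=0$ or $S+\omega$ is the whole space.
\end{lem}

\begin{proof}
Let $0\ne P\in S\cap\omega$. Let $u$ be a linear form vanishing on $S+\omega$, and $u_i$ its value on the class of $1/(t-z_i)$. Modulo $\omega$ we have $\nabla_iP\equiv\mu_iP(z_i)/(t-z_i)$. Hence $P(z_i)u_i=0$, and at most $d-1$ of the $u_i$ are nonzero. By \eqref{Hchi}, $\sum_i\mu_iQ(z_i)u_i=0$ for all $Q$ of degree at most $d+1$. Therefore all $u_i$ vanish, and $u=0$.
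\end{proof}

\subsection{Proof of Theorem \ref{thm ab}}

Let $h$ be the length of the orbit of $\tau$ under $\chi\mapsto\chi^p$. Write $H_j$, $\omega_j$ for the modules of the character $\tau^{p^j}$, $j\in\Z/h\Z$, and put $\nu_j=\rk(H_j/\omega_j)$. Let $d=\rk\omega_0$ and $\nu=\nu_0=n-2-d$. By the choice of $\tau$ we have $1\leq d\leq n-3$.

Put $V_j=\Lambda^\nu H_j$ and $a_j=\max(0,\nu-\nu_j)$. Frobenius maps $H_j$ to $H_{j+1}$. By Mazur's theorem and Lemma \ref{lem fil}, the maps $\Psi_j=p^{-a_j}\Lambda^\nu F:V_j\to V_{j+1}$ are integral, and
\begin{equation}
\label{ker3}
\ker\bar\Psi_{j,x}=\Fil^{a_j+1}\bar V_{j,x}\,.
\end{equation}
Let $\pi:\bar V_0\to\det(\bar H_0/\bar\omega_0)\cong\bar{\mc O}$ be the projection. It satisfies \eqref{ker}. Choose $s_0$ with $\pi(s_0)=1$ in the top exterior power of a complement of $\bar\omega_0$, and define $s_1,\dots,s_h$ as in Section \ref{sec Ha}.

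The map $\bar\Psi_{j,x}$ sends a decomposable vector to a decomposable vector or to zero. To see this, lift the vector to a decomposable vector over $W$ and note that its image satisfies the Pl\"ucker relations. So all the $s_j$ satisfy the Pl\"ucker relations.

We have $s_1\ne0$. Suppose that $1\leq j\leq h$ and $s_j\ne0$. Then the horizontal section $s_j$ defines a horizontal subspace $S_j\subset\bar H_j\ox k(z)$ of dimension $\nu$. By Lemma \ref{lem gen}, it meets $\bar\omega_j\ox k(z)$ in a subspace of dimension exactly $a_j$. This means that $s_j\notin\Fil^{a_j+1}\bar V_j$. For $j<h$ we get $s_{j+1}\ne0$ by \eqref{ker3}. For $j=h$ we get $\pi(s_h)\ne0$, and $S_h$ is complementary to $\bar\omega_0\ox k(z)$. By Section \ref{sec coh}, the preimage of $S_h$ in the space $\mc E$ over $k(z)$ is a flat complement.

Suppose that $\pi(s_h)$ vanishes at no point with distinct coordinates. Then
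\[
\xi=s_h\wedge[1]\wedge[t]\wedge\dots\wedge[t^{d-1}]
\]
generates $\det\bar H_0$. Since $s_h$ is horizontal, \eqref{Bj} gives $\nabla_j\xi=\theta_j\xi$. By Lemma \ref{lem det} the functions $\theta_j$ have the form \eqref{log}. This contradicts Theorem \ref{thm flat}.

So the nonzero function $\pi(s_h)$ vanishes at some point $x$ with distinct coordinates. The $F$-crystal $V_0\oplus\dots\oplus V_{h-1}$ has least slope $\big(\sum_ja_j+\lambda(\Psi_x)\big)/h$ at $x$, and by Lemma \ref{lem Ha} the point $x$ is a jump point of it. This $F$-crystal is a direct summand of the $\nu$-th exterior power of the first cohomology of the family. The theorem follows from Lemma \ref{lem sum}.
\qed

\subsection{Example}

The condition $p>m$ cannot be replaced by $p\geq m-1$. Let $m=4$, $p=3$, and consider the curves of genus two
\[
y^4=(t-z_1)(t-z_2)^2(t-z_3)^2(t-z_4)^3 .
\]
The family is indefinite. The Cartier operator interchanges the two one-dimensional eigenspaces of holomorphic differentials. The cubes of its two entries are the coefficients of $t^2$ in
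\[
(t-z_1)^2(t-z_2)(t-z_3),\qquad (t-z_2)(t-z_3)(t-z_4)^2 .
\]
In characteristic $3$ these coefficients equal $(z_1-z_2)(z_1-z_3)$ and $(z_4-z_2)(z_4-z_3)$. Hence every smooth curve of the family is ordinary.

\end{document}
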